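\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{assm}{Assumption}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathcal N}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathbf E}
\newcommand{\m}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\title{Nonperturbative localization for quasiperiodic Schr\"odinger operators with arbitrary smooth sampling functions, off a zero-dimensional set of energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
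\maketitle

\begin{abstract}
Let $H=\eps\Delta+V$ act on $\ell^2(\Z)$, with $V$ sampled from an arbitrary $v\in C^\infty(\T^d)$ along a translation. For every $\eps>0$ and almost every frequency and phase, we prove Anderson localization in the region of positive Lyapunov exponent, outside a phase-independent set of energies of Hausdorff dimension zero. No non-degeneracy is assumed. There is a version for finite smoothness, which for $d=1$ covers every $C^2$ function. If $\nabla v\neq0$ almost everywhere, the proportion of localized states tends to one as $\eps\to0$, for most frequencies. We also show that positivity of the Lyapunov exponent at all energies has no frequency-independent threshold, even in the cosine-like class.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

Let $v$ be a real function on $\T^d=\R^d/\Z^d$, $d\ge1$. Given a frequency $\alpha\in\T^d$, a phase $\theta\in\T^d$ and an interaction $\eps>0$, define
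\begin{equation}
(H(\theta)\psi)(n)=\eps\big(\psi(n+1)+\psi(n-1)\big)+v(\theta+n\alpha)\psi(n),\qquad \psi\in\ell^2(\Z).
\end{equation}
We call $H(\theta)$ \emph{Anderson localized on} a Borel set $X\subset\R$ if the range of $\mathbf 1_X(H(\theta))$ has an orthonormal basis of exponentially decaying eigenvectors.

For nonconstant real-analytic $v$ there is a nonperturbative theory, which has two steps. The Lyapunov exponent is positive at all energies once $\eps$ is below a threshold independent of $\alpha$ \cite{Her83,SS91,Bou05}. Positivity then implies localization for almost every $\alpha$ \cite{Jit99,BG00,BouBook}. Forman and VandenBoom \cite{FV21} point out that for smooth $v$ only perturbative methods have succeeded. We examine both steps for an arbitrary smooth function.

We write $\alpha\in DC_{\kappa,\tau}$, and call $\alpha$ Diophantine, if $\|k\cdot\alpha\|_\T\ge\kappa|k|^{-\tau}$ for all nonzero $k\in\Z^d$. Let $L(E)$ be the Lyapunov exponent, $\mu_\theta$ the spectral measure of $H(\theta)$ and $\delta_0$, and $\N=\int\mu_\theta\,d\theta$ the density of states. The pointwise H\"older exponent of $\N$ is
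\[
h(E)=\liminf_{\eta\downarrow0}\frac{\log\N([E-\eta,E+\eta])}{\log\eta}\in[0,\infty].
\]
It does not depend on $\theta$, and the set $\{h\le s\}$ has Hausdorff dimension at most $s$.

\begin{thm*}[Main Theorem]
Let $v\in C^K(\T^d,\R)$ with $2\le K\le\infty$, let $\eps>0$, and put $s=2d/(K+2)$. For almost every $\alpha$ and almost every $\theta$, the operator $H(\theta)$ is Anderson localized on
\[
\mathcal L=\{E:\ L(E)>0,\ h(E)>s\},
\]
and each eigenvector with eigenvalue $E\in\mathcal L$ satisfies $|\psi(n)|\le e^{-(L(E)-o(1))|n|}$.

In particular, for $v\in C^\infty$ localization holds on $\{L>0\}$ outside a set of energies that is independent of $\theta$ and has Hausdorff dimension zero.
\end{thm*}

A set with $\N(X)=0$ has zero spectral projection for almost every $\theta$. So for smooth $v$ and almost every $\alpha$, localization is complete on any interval where $L>0$ and the integrated density of states is H\"older continuous, with any exponent.

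The excluded set is Lebesgue-null when $K>2d-2$, which for $d=1$ allows every $C^2$ function. In that case the a.c./localized dichotomy holds off a null set.

\begin{cor}\label{c:dich}
Let $v\in C^K$ with $K\ge2$ and $K>2d-2$, and let $\eps>0$. For almost every $\alpha$ there is a Lebesgue-null set $Z$ such that, for almost every $\theta$, $H(\theta)$ is purely absolutely continuous on $\{L=0\}\setminus Z$ and Anderson localized on $\{L>0\}\setminus Z$. If $\N$ is absolutely continuous, then almost every $H(\theta)$ has no singular continuous spectrum.
\end{cor}

At small interaction, $\mathcal L$ carries nearly all states. Here nothing is assumed about $L$ or $\N$.

\begin{thm}\label{t:mass}
Let $v\in C^K$ with $K\ge2$ and $K>2d-2$, and fix $\kappa,\tau$. There are $C,c>0$ such that for every $\eps\in(0,1)$ and every $\alpha\in DC_{\kappa,\tau}$,
\[
\int_{\T^d}|\nabla v(\theta)|^2\,\mu_\theta(\R\setminus\mathcal L)\,d\theta\le C\eps^{c}.
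\]
If $\nabla v\ne0$ almost everywhere, then $\N(\mathcal L)\to1$ as $\eps\to0$, uniformly on $DC_{\kappa,\tau}$.
\end{thm}

The first step of the analytic theory, on the other hand, fails in the smooth topology.

\begin{thm}\label{t:neg}
Let $d=1$, $\eps>0$, $\eta>0$ and $2\le K<\infty$. There are a real-analytic $v$ with $\|v-\cos2\pi(\cdot)\|_{C^K}<\eta$, an open interval of frequencies, and an open interval $J$ of energies with the following property. For every irrational $\alpha$ in the first interval, $J$ meets the spectrum, $L$ vanishes on the spectrum in $J$, and no $H(\theta)$ is Anderson localized.
\end{thm}

Earlier localization theorems beyond the analytic class restrict either the shape of $v$ or the growth of its derivatives. For $C^2$ cosine-like functions on the circle and $\eps<\eps_0(v,\alpha)$, the theory goes back to Sinai \cite{Sin87} and Fr\"ohlich--Spencer--Wittwer \cite{FSW90}. Wang--Zhang \cite{WZ15} proved uniform positivity of $L$, Forman--VandenBoom \cite{FV21} proved localization without evenness, and Cao--Shi--Zhang \cite{CSZ23} treated $\Z^d$ lattices. Chulaevsky--Sinai \cite{CS89} gave a perturbative scheme for two frequencies under genericity hypotheses.

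Gevrey functions with a transversality condition were handled by Eliasson \cite{Eli97} and Klein \cite{Kle05,Kle14}, and \cite{Kle05} is nonperturbative for one frequency and Gevrey order below two. For more general differentiable functions at small $\eps$, Bjerkl\"ov \cite{Bje05} obtained positive exponents for most frequencies and energies, and Chan \cite{Cha08} obtained them for typical variations of $v$. Other nonperturbative results concern monotone, discontinuous $v$; see \cite{JK19} and the recent \cite{JLS26}. The fixed-frequency theorem of \cite{CSZ26} assumes analyticity.

\subsection{What this paper accomplishes}

The closest results are those of Bourgain--Goldstein \cite{BG00} and Forman--VandenBoom \cite{FV21}. Relative to them we make three advances.
\begin{enumerate}
\item We derive localization from positivity of $L$ with no analyticity, transversality or smallness, for any number of frequencies.
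\item We show that most states are localized at small interaction, whatever the critical points of $v$ look like, provided they form a null set.
\item We show that the threshold in \cite{FV21}, which depends on the Morse constants of $v$ and the Diophantine constants of $\alpha$, cannot be made to depend on the Morse constants alone.
\end{enumerate}

\subsubsection{Replacing subharmonicity}
For non-analytic $v$ the Lyapunov exponent can be discontinuous \cite{WY13,XZ26}, so large deviation estimates that are uniform in the energy cannot be expected. We work at one energy at a time. If $h(E)>0$, every large box has sublinearly many eigenvalues near $E$, and this forces Green's function decay (Proposition \ref{p:green}). Bounding determinants through the distribution of eigenvalues is an idea used for monotone potentials in \cite{JK19}.

\subsubsection{Eliminating double resonances with two derivatives}
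As in \cite{BG00}, we remove double resonances by varying $\alpha$. Semialgebraic complexity bounds are not needed for this step. The sum of the lowest eigenvalues of a matrix is a concave function of the matrix, and this controls the total curvature of every Rellich function (Lemma \ref{l:curv}, Proposition \ref{p:elim}).

\subsubsection{What remains open}
We do not know whether $\N$ can charge $\{L>0,\,h=0\}$ for a smooth $v$ and a set of frequencies of positive measure. We therefore fall short of complete localization for every smooth function. We also exclude a null set of frequencies that depends on $v$ and $\eps$, so our theorems do not contain the fixed-frequency result of \cite{FV21}.

\subsection{Idea of the proof}

Let $u$ be a polynomially bounded solution at an energy $E\in\mathcal L$, and let $N$ be large. Since $L(E)>0$, the energy $E$ is very close to an eigenvalue $\E(\theta)$ of a box of size $N^{o(1)}$ around the origin. Since also $h(E)>0$, the solution decays exponentially at distance $N$ unless a second small box, at a distance $n$ of roughly that order, has an eigenvalue close to $\E(\theta)$.

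Now vary $\alpha$ with $\theta+n\alpha$ held fixed. The distant box hardly changes, while $\E$ moves with velocity about $-n\nabla\E$. If $\nabla\E$ is not too small, the resonance is destroyed for most parameters, no matter how the distant eigenvalue depends on its phase.

The energies at which $\nabla\E$ is small are near-critical values. An argument in the style of Yomdin's quantitative Sard theorem \cite{Yom83} confines them to a set of dimension at most $s$, and $\N$ does not charge such a set inside $\{h>s\}$. For analytic $v$, small slopes were discarded by Sard-type bounds in \cite{GS11}, and with the help of H\"older continuity of $\N$ in \cite{HSY26}.

\subsubsection{A brief roadmap}
Section \ref{s:green} contains the fixed-energy estimates, Section \ref{s:crit} treats near-critical values, and Section \ref{s:elim} removes double resonances. Section \ref{s:loc} proves the Main Theorem and Corollary \ref{c:dich}. Sections \ref{s:mass} and \ref{s:neg} prove Theorems \ref{t:mass} and \ref{t:neg}, and can be read independently of Sections \ref{s:green}--\ref{s:loc}.

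\subsection{Notation and preliminaries}

For $\Lambda=[a,b]\subset\Z$, let $H^\Lambda(\theta)$ be the Dirichlet restriction and $R^\Lambda=(H^\Lambda(\theta)-z)^{-1}$. The eigenvalues of $H^\Lambda$ are simple. Hence the Rellich functions $\E_1^\Lambda<\dots<\E^\Lambda_{|\Lambda|}$ are as smooth in $(\theta,\alpha)$ as $v$ is. The symbol $\nabla$ refers to $\theta$.

Put $P_\Lambda(\theta,z)=\eps^{-|\Lambda|}\det(z-H^\Lambda(\theta))$ and $P_\emptyset=1$. The transfer matrix $A_n(\theta,z)$ across $[1,n]$ has determinant one. Up to sign, its entries are $P_{[1,n]}$, $P_{[2,n]}$, $P_{[1,n-1]}$ and $P_{[2,n-1]}$. Cramer's rule gives
\begin{equation}\label{e:cramer}
\eps|R^\Lambda(m,n)|=\frac{|P_{[a,m-1]}|\,|P_{[n+1,b]}|}{|P_\Lambda|},\qquad a\le m\le n\le b.
\end{equation}
A solution of $Hu=zu$ on $\Lambda$ obeys the Poisson formula
\begin{equation}\label{e:poisson}
u(n)=-\eps R^\Lambda(n,a)u(a-1)-\eps R^\Lambda(n,b)u(b+1),\qquad n\in\Lambda.
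\end{equation}

We use the following standard facts, valid when translation by $\alpha$ is minimal.
\begin{enumerate}
\item[(F1)] $L(E)=\int\log|E-E'|\,d\N(E')-\log\eps$ (Thouless). The function $L$ is upper semicontinuous, and $\max_\theta\|A_n(\theta,E)\|\ge e^{nL(E)}$.
\item[(F2)] For fixed $E$, $\max_\theta\|A_n(\theta,E)\|\le e^{nL(E)+o(n)}$ \cite{Fur97}.
\item[(F3)] For continuous $f$, $|\Lambda|^{-1}\sum_jf(\E_j^\Lambda(\theta))\to\int f\,d\N$ as $|\Lambda|\to\infty$, uniformly in $\theta$.
\item[(F4)] For spectrally almost every $E$, the equation $H(\theta)u=Eu$ has a nonzero polynomially bounded solution (Schnol).
\item[(F5)] $\dim_H\{h\le s\}\le s$, and $\N(Y\cap\{h>s\})=0$ for every Borel set $Y$ with $\dim_HY\le s$ \cite[Proposition 2.3]{Fal97}.
\end{enumerate}
The next three lemmas are proved in the Appendix.

\begin{lem}\label{l:equi}
Let $\alpha\in DC_{\kappa,\tau}$ and $c_0=1/(4(d+\tau))$. For Lipschitz $f$, every $\theta$, and every interval $\Lambda$ of length $\ell$,
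\[
\Big|\frac1\ell\sum_{n\in\Lambda}f(\theta+n\alpha)-\int f\Big|\le C\ell^{-c_0}\big(\|f\|_\infty+\operatorname{Lip}f\big).
\]
Every orbit segment of length at least $Cr^{-(d+1)/c_0}$ meets every ball of radius $r\le1/2$. Here $C=C(d,\kappa,\tau)$.
\end{lem}

\begin{lem}\label{l:curv}
Let $G(t)$ be a $C^2$ family of real symmetric $\ell\times\ell$ matrices with $\|G''\|\le D$, simple eigenvalues $E_1<\dots<E_\ell$, and unit eigenvectors $\psi_j$. Then $(E_1+\dots+E_j)''\le\ell D$ for every $j$. If $G$ is $1$-periodic, then also
\begin{equation}\label{e:curv}
\int_0^1|E_j''|\,dt\le4\ell D,\qquad\quad
\int_0^1\sum_{i\ne k}\frac{|\langle\psi_i,G'\psi_k\rangle|^2}{|E_i-E_k|}\,dt\le\ell^2D.
\end{equation}
\end{lem}

\begin{lem}\label{l:sard}
Let $\ell\ge2$. Let $G(\theta)$ be a tridiagonal matrix of size at most $\ell$, with off-diagonal entries $1$, whose diagonal entries are real polynomials of degree at most $K$ in $\theta\in\R^d$. Let $E_j(\theta)$ be its ordered eigenvalues, $Q$ a closed cube of side $r$, and $\rho>0$. Then
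\[
\bigcup_j\{E_j(\theta):\ \theta\in Q,\ |\nabla E_j(\theta)|\le\rho\}
\]
is covered by $\ell^{C}$ intervals of length $\rho r$, where $C=C(d,K)$.
\end{lem}

In Sections \ref{s:green}--\ref{s:loc} we take $\eps=1$. This loses nothing, since we may divide $H$ by $\eps$.

\section{Green's function decay at a fixed energy}\label{s:green}

We show here that at a H\"older point of $\N$, a box can lack Green's function decay only by having an eigenvalue extremely close to $E$. We also locate a generalized eigenvalue near the spectrum of a short box.

\begin{assm}\label{a:E}
The frequency is Diophantine, $L=L(E)>0$, and there is $p\in(0,1)$ such that $\N([E-\eta,E+\eta])\le C\eta^p$ for all $\eta>0$.
\end{assm}

The last condition holds whenever $h(E)>0$. We work under Assumption \ref{a:E} throughout this section. Constants and $o(\cdot)$ terms may depend on $v$, $\alpha$ and $E$. In the first two statements they do not depend on $\theta$ or on the position of $\Lambda$.

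\begin{lem}\label{l:count}
Let $|\Lambda|=\ell$, and let $n(\eta)$ be the number of eigenvalues of $H^\Lambda(\theta)$ in $[E-\eta,E+\eta]$. Then $n(\eta)\le C\ell\eta^p$ for $\ell^{-c_0/2}\le\eta\le1$.
\end{lem}

\begin{proof}
Let $f(\theta)=\eta\operatorname{Im}\langle\delta_0,(H(\theta)-E-i\eta)^{-1}\delta_0\rangle$. Then $0\le f\le1$, the resolvent identity gives $\operatorname{Lip}f\le C/\eta$, and
\[
\int f\,d\theta=\int\frac{\eta^2}{(E'-E)^2+\eta^2}\,d\N(E')\le C\eta^p.
\]
Cutting the two bonds at the ends of $\Lambda$ changes the resolvent by an operator of rank at most $4$ and norm at most $2/\eta$. By Lemma \ref{l:equi},
\[
\tfrac12n(\eta)\le\eta\operatorname{Im}\operatorname{tr}R^\Lambda(E+i\eta)\le8+\sum_{n\in\Lambda}f(\theta+n\alpha)\le8+C\ell\eta^p+C\ell^{1-c_0}\eta^{-1}.
\]
In the stated range of $\eta$, each term is at most $C\ell\eta^p$.
\end{proof}

\begin{prop}\label{p:green}
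Put $\zeta=pc_0/4$. If $|\Lambda|=\ell$ and $\dist(E,\spec H^\Lambda(\theta))\ge e^{-\ell^\zeta}$, then
\[
|R^\Lambda(m,n)|\le e^{-L|m-n|+o(\ell)},\qquad m,n\in\Lambda.
\]
\end{prop}

\begin{proof}
Fix $t\in(0,1)$. We have
\[
\log|P_\Lambda(\theta,E)|=\sum_j\log\max\{|\E_j^\Lambda-E|,t\}-\int_0^tn(\eta)\,\frac{d\eta}\eta.
\]
By (F3) and (F1), the sum is at least $\ell L-o(\ell)$. The function $n(\eta)$ vanishes for $\eta<e^{-\ell^\zeta}$. By Lemma \ref{l:count}, it is at most $C\ell^{1-pc_0/2}$ for $\eta\le\ell^{-c_0/2}$, and at most $C\ell\eta^p$ for larger $\eta$. So the integral is at most $C\ell^{1-pc_0/2+\zeta}+C\ell t^p$.

Since $t$ is arbitrary, $|P_\Lambda|\ge e^{\ell L-o(\ell)}$. Insert this and (F2) into \eqref{e:cramer}.
\end{proof}

\begin{prop}\label{p:near}
Suppose $H(\theta)u=Eu$ has a nonzero polynomially bounded solution, and let $\beta\in(0,1)$. For every large $N$ there is an interval $\Lambda\subset[-N^\beta,N^\beta]$ with
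\[
\dist(E,\spec H^\Lambda(\theta))\le N^{-3}.
\]
\end{prop}

\begin{proof}
Let $k=\lceil B\log N\rceil$, where $B$ is a large constant. By (F1) there are a phase $\theta_0$ and an interval $I\subset[1,k]$ of length at least $k-2$ with $|P_I(\theta_0,E)|\ge\frac12e^{Lk}$. Telescoping the matrix product and using (F2) gives
\[
\|A_k(\theta',E)-A_k(\theta_0,E)\|\le|\theta'-\theta_0|\,e^{Lk+o(k)}.
\]
Hence $|P_I(\cdot,E)|\ge\frac14e^{Lk}$ on a ball of radius $e^{-o(k)}=N^{-o(1)}$.

By Lemma \ref{l:equi}, the orbit of $\theta$ enters this ball at times $n_\pm$ with $N^\beta/4\le\pm n_\pm\le N^\beta/2$. Let $m_\pm$ be a middle site of $I+n_\pm$. Applying \eqref{e:cramer}, (F2) and \eqref{e:poisson} on these two intervals, we get
\[
|u(m_\pm)|\le e^{-Lk/2+o(k)}N^{C}\le N^{-4}
\]
if $B$ is large enough. Take $\Lambda=[m_-+1,m_+-1]$. Then $\|(H^\Lambda-E)(u|_\Lambda)\|\le2N^{-4}$, while $\|u|_\Lambda\|^2\ge|u(0)|^2+|u(1)|^2>0$.
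\end{proof}

\section{Near-critical values of Rellich functions}\label{s:crit}

Rellich functions may have huge derivatives near avoided crossings, so Sard's theorem does not apply to them with useful constants. We replace $v$ by Taylor polynomials instead. The difficulty is to compare the gradients of the exact and approximate eigenvalues without a lower bound on eigenvalue spacings. Concavity makes this comparison possible.

\begin{prop}\label{p:crit}
Let $v\in C^K$ with $2\le K<\infty$. There is $C=C(v,K)$ with the following property. Let $\alpha\in\T^d$, $\ell\ge2$, $|\Lambda|\le\ell$, $1/r\in\mathbb N$, and $r^{K/2}\le\rho\le1$. Then there are
\begin{enumerate}
\item a union $Y\subset\R$ of at most $\ell^Cr^{-d}$ intervals of length $\rho r$, and
\item a set $\Theta\subset\T^d$ of measure at most $C\ell^2r^{K/2}/\rho$,
\end{enumerate}
such that for every $\theta\notin\Theta$ and every $j$,
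\[
\E^\Lambda_j(\theta)\notin Y\quad\Longrightarrow\quad|\nabla\E^\Lambda_j(\theta)|>\rho.
\]
\end{prop}

\begin{proof}
Divide $\T^d$ into $r^{-d}$ cubes of side $r$. For each cube $Q$, replace every diagonal entry $v(\theta+n\alpha)$ of $H^\Lambda$ by its Taylor polynomial of degree $K$ about the center of $Q$. Call the resulting matrix $\widetilde H$ and its ordered eigenvalues $\widetilde\E_j$. On the concentric cube of side $3r$, we have $\|H^\Lambda-\widetilde H\|\le Cr^K$, and the second derivatives of both matrices are bounded by $C$.

Fix $j$ and a coordinate vector $e$. Put $F=\E_1+\dots+\E_j$ and $\widetilde F=\widetilde\E_1+\dots+\widetilde\E_j$. Let $t=r^{K/2}\le r$, and define
\[
D^+F(\theta)=\frac{F(\theta+te)-F(\theta)}t,\qquad D^-F(\theta)=\frac{F(\theta)-F(\theta-te)}t.
\]
By Lemma \ref{l:curv}, $\partial_e^2F\le C\ell$. Taylor's formula therefore gives
\[
D^+F-C\ell t\le\partial_eF\le D^-F+C\ell t.
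\]
The same inequalities hold for $\widetilde F$ on $Q$. Moreover $|D^\pm\widetilde F-D^\pm F|\le C\ell r^K/t=C\ell t$ there. So $\partial_eF$ and $\partial_e\widetilde F$ both lie in $[D^+F-C\ell t,\ D^-F+C\ell t]$, and
\[
|\partial_eF-\partial_e\widetilde F|\le D^-F-D^+F+C\ell t\qquad\text{on }Q.
\]
The right side does not refer to $Q$, and $D^-F-D^+F$ has mean zero on $\T^d$. Summing over the cubes and subtracting consecutive partial sums, we obtain
\[
\int_{\T^d}|\nabla\E_j-\nabla\widetilde\E_j|\,d\theta\le C\ell t.
\]

Let $\Theta$ be the set where $|\nabla\E_j-\nabla\widetilde\E_j|>\rho$ for some $j$. Chebyshev's inequality gives $|\Theta|\le C\ell^2t/\rho$. Suppose $\theta\notin\Theta$ and $|\nabla\E_j(\theta)|\le\rho$. Then $|\nabla\widetilde\E_j(\theta)|\le2\rho$ and $|\E_j(\theta)-\widetilde\E_j(\theta)|\le Cr^K\le C\rho r$. Apply Lemma \ref{l:sard} with $2\rho$ on each cube, and enlarge the resulting intervals by $C\rho r$. Their union is contained in a set $Y$ of the required form.
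\end{proof}

\section{Elimination of double resonances}\label{s:elim}

We now show that an eigenvalue with non-small gradient rarely resonates with a distant box. Only two derivatives of $v$ are used.

\begin{prop}\label{p:elim}
Let $v\in C^2$. There is $C=C(v)$ with the following property. Let $\ell\ge1$, $\Lambda,\Lambda'\subset[-\ell,\ell]$, $0<\rho\le1$, $\delta>0$ and $|n|\ge C\ell/\rho$. Consider the set of $(\theta,\alpha)\in\T^{2d}$ such that, for some $i$ and $k$,
\[
|\nabla\E_i^\Lambda(\theta)|>\rho\qquad\text{and}\qquad|\E^\Lambda_i(\theta)-\E_k^{\Lambda'}(\theta+n\alpha)|\le\delta.
\]
This set has measure at most $C\ell^3\delta/\rho^2$.
\end{prop}

\begin{proof}
Fix $i$, $k$ and a coordinate $m$. It suffices to bound by $C\ell\delta/\rho^2$ the measure of the set where the second inequality holds and $|\partial_{\theta_m}\E_i^\Lambda|>\rho/\sqrt d$.

Make the measure-preserving substitution $\theta'=\theta+n\alpha$. Fix $\theta'$ and all coordinates of $\alpha$ except $t=\alpha_m$. The two matrices now have diagonal entries
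\[
v(\theta'+(j-n)\alpha),\ j\in\Lambda,\qquad\text{and}\qquad v(\theta'+j\alpha),\ j\in\Lambda'.
\]
They are $1$-periodic in $t$, with second derivatives bounded by $Cn^2$. Let $g(t)$ be the difference of the two chosen eigenvalues. By \eqref{e:curv}, $\int_0^1|g''|\le C\ell n^2$.

By the Feynman--Hellmann formula, $g'=-n\,\partial_{\theta_m}\E_i^\Lambda+O(\ell)$. Our assumption on $n$ thus gives $|g'|\ge|n|\rho/(2\sqrt d)$ on the set in question. Put $\chi(x)=\max\{-\delta,\min\{x,\delta\}\}$ and integrate by parts:
\[
\int_{\{|g|\le\delta\}}(g')^2\,dt=\int_0^1(\chi\circ g)'\,g'\,dt=-\int_0^1(\chi\circ g)\,g''\,dt\le C\delta\ell n^2.
\]
The relevant set of $t$ therefore has measure at most $C\ell\delta/\rho^2$. Now integrate over the remaining variables.
\end{proof}

\section{Localization}\label{s:loc}

We use Sections \ref{s:crit} and \ref{s:elim} to remove a null set of parameters and a thin set of energies. Section \ref{s:green} then gives decay of all remaining generalized eigenfunctions.

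\subsection{The exceptional sets}

Assume first that $K<\infty$, and fix $0<\beta<1/100$. Let $N$ run over large powers of $2$, and put
\[
\ell=\lceil N^\beta\rceil,\qquad\rho=N^{-1/2},\qquad\delta=N^{-3},\qquad r^{-1}=\lceil N^{(1+10\beta)/K}\rceil.
\]

\begin{lem}\label{l:bad}
For almost every $\alpha$ there are open sets $Y_N\subset\R$ with
\[
\dim_H\big(\limsup_NY_N\big)\le s(\beta):=\frac{C\beta+d(1+10\beta)/K}{1/2+(1+10\beta)/K},\qquad C=C(v,K),
\]
such that the following holds for almost every $\theta$ and all large $N$. If $E\notin Y_N$ and $\dist(E,\spec H^\Lambda(\theta))\le\delta$ for some $\Lambda\subset[-\ell,\ell]$, then
\begin{equation}\label{e:nonres}
\dist\big(E,\spec H^{[n-\ell,n+\ell]}(\theta)\big)>\delta\qquad\text{for all }N^{3/4}\le|n|\le2N.
\end{equation}
\end{lem}

\begin{proof}
Fix $\alpha$ and apply Proposition \ref{p:crit} to each of the $O(\ell^2)$ intervals $\Lambda\subset[-\ell,\ell]$. Since $r^{K/2}/\rho\le N^{-5\beta}$, the union of the sets $\Theta$ has measure at most $C\ell^4N^{-5\beta}\le CN^{-\beta}$. This is summable over dyadic $N$.

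Let $Y_N$ be the open $2\delta$-neighborhood of the union of the sets $Y$. It consists of at most $N^{C\beta}r^{-d}$ intervals of length at most $2\rho r$. For $s'>s(\beta)$ the sum of $N^{C\beta}r^{-d}(\rho r)^{s'}$ over dyadic $N$ converges, which proves the dimension bound.

Next apply Proposition \ref{p:elim} with $2\delta$ in place of $\delta$, with $\Lambda'=[-\ell,\ell]$, and with all $\Lambda\subset[-\ell,\ell]$ and $N^{3/4}\le|n|\le2N$. The condition $|n|\ge C\ell/\rho$ holds for large $N$. The exceptional sets have total measure at most
\[
CN\ell^5\delta/\rho^2\le CN^{-1+5\beta},
\]
which is also summable. By Borel--Cantelli and Fubini, for almost every $\alpha$, almost every $\theta$ avoids both kinds of exceptional set for all large $N$.

For such $\theta$ and $N$, let $E\notin Y_N$ and $|E-\E_i^\Lambda(\theta)|\le\delta$. Then $\E_i^\Lambda(\theta)\notin Y$, so $|\nabla\E_i^\Lambda(\theta)|>\rho$. Hence $\E_i^\Lambda(\theta)$ is at distance more than $2\delta$ from the spectrum of $H^{\Lambda'}(\theta+n\alpha)$. This matrix is $H^{[n-\ell,n+\ell]}(\theta)$, so \eqref{e:nonres} follows.
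\end{proof}

\subsection{Proofs of the Main Theorem and Corollary \ref{c:dich}}

\begin{proof}[Proof of the Main Theorem]
Apply Lemma \ref{l:bad} along a sequence $\beta\to0$. If $K=\infty$, do this for every finite order of smoothness as well. Fix a Diophantine $\alpha$ for which all of these countably many conclusions hold. Let $Y_\infty$ be the intersection of the corresponding sets $\limsup_NY_N$.

Since $s(\beta)\to2d/(K+2)$, we have $\dim_HY_\infty\le s$. By (F5), $\N(Y_\infty\cap\mathcal L)=0$. Fix $\theta$ for which all the conclusions of Lemma \ref{l:bad} hold and $\mathbf 1_{Y_\infty\cap\mathcal L}(H(\theta))=0$. Almost every $\theta$ qualifies.

Let $E\in\mathcal L\setminus Y_\infty$, and let $u\neq0$ be a polynomially bounded solution at energy $E$. Assumption \ref{a:E} holds. For one of our choices of parameters, $E\notin Y_N$ for all large $N$. Proposition \ref{p:near} and Lemma \ref{l:bad} then give \eqref{e:nonres} for all large $N$.

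As $\delta\ge e^{-(2\ell+1)^\zeta}$ for large $N$, Proposition \ref{p:green} and \eqref{e:poisson} yield
\[
|u(n)|\le e^{-(L(E)-o(1))\ell}\max_\pm|u(n\pm(\ell+1))|,\qquad N^{3/4}\le|n|\le2N.
\]
Starting from $N/2\le|n|\le N$, this inequality can be iterated $\lfloor(|n|-N^{3/4})/(\ell+1)\rfloor$ times. The polynomial bound on $u$ then gives $|u(n)|\le e^{-(L(E)-o(1))|n|}$.

By (F4), the spectral measure on $\mathcal L$ is therefore carried by eigenvalues, and their eigenvectors decay at the stated rate.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:dich}]
Here $s<1$, so $\{h\le s\}$ is Lebesgue-null. Kotani's formula \cite{Kot97} (see \cite{Dam07} for the discrete case) states that on $\{L=0\}$ the absolutely continuous part of $\N$ equals $\int\mu_{\theta,\mathrm{ac}}\,d\theta$. So the restriction of $\int\mu_{\theta,\mathrm{sing}}\,d\theta$ to $\{L=0\}$ is carried by a Lebesgue-null set $Z_0$. By covariance, the same is true with any $\delta_n$ in place of $\delta_0$. Take $Z=Z_0\cup\{h\le s\}$. If $\N$ is absolutely continuous, then $\N(Z)=0$.
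\end{proof}

\section{The proportion of localized states}\label{s:mass}

We now restore $\eps$ and prove that $\N$ is mostly absolutely continuous when $\eps$ is small.

\begin{prop}\label{p:ac}
Let $v\in C^2(\T^d)$ and fix $\kappa,\tau$. There are $C,c>0$ such that for $\eps\in(0,1)$, $\alpha\in DC_{\kappa,\tau}$ and every Borel set $X$,
\[
\int|\nabla v(\theta)|^2\mu_\theta(X)\,d\theta\le C|X|+C\eps^c,\qquad\text{and}\qquad|\{L=0\}|\le C\eps^c.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:mass}]
Take $X=\R\setminus\mathcal L$. It differs from $\{L=0\}$ by a Lebesgue-null set, so the first claim follows. For the second, note that $\N(X)\le|\{|\nabla v|<t\}|+Ct^{-2}\eps^c$ for every $t>0$.
\end{proof}

In proving Proposition \ref{p:ac} we may assume that $\eps$ is small. Constants depend only on $v$, $\kappa$ and $\tau$.

\subsection{A sum rule}

Fix a coordinate $m$. Let $W=\partial_{\theta_m}H$, which is multiplication by $\partial_mv(\theta+n\alpha)$. Call a bounded measurable family $A(\theta)$ covariant if $A(\theta+\alpha)$ is $A(\theta)$ conjugated by the shift, as it is for $H$. On such families,
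\[
\Tr A=\int\langle\delta_0,A(\theta)\delta_0\rangle\,d\theta
\]
is a trace. Left and right multiplication by $H$ are commuting self-adjoint operators for the inner product $\Tr(A^*B)$. Let $\m$ be their joint spectral measure in the vector $W$, so that
\[
\int f(E)g(E')\,d\m(E,E')=\Tr\big(f(H)Wg(H)W\big).
\]
This is the analogue for the phase variable of the current-current correlation measure; compare \cite{KLM07}. Its marginal is
\begin{equation}\label{e:marg}
\m(X\times\R)=\int|\partial_mv(\theta)|^2\mu_\theta(X)\,d\theta.
\end{equation}

\begin{lem}\label{l:sum}
For every interval $J$ of positive length, $\m(J\times J)\le C|J|$. Consequently $\m(\{(E,E):E\in X\})\le C|X|$ for every Borel set $X$.
\end{lem}

\begin{proof}
Let $f$ be a polynomial. The $\theta_m$-derivative of $\langle\delta_0,f(H)W\delta_0\rangle$ has mean zero, that is,
\[
\int\frac{f(E)-f(E')}{E-E'}\,d\m=-\Tr\big(f(H)\,\partial_{\theta_m}W\big).
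\]
Here the quotient means $f'(E)$ on the diagonal. The identity extends to $f\in C^1$ by approximation. Choose $f$ nondecreasing, with $f'=1$ on $J$ and $|f|\le|J|$. The second claim follows by covering $X$ with intervals.
\end{proof}

It remains to show that $\m$ has little mass off the diagonal.

\subsection{Confinement at most energies}

Put $\sigma=c_0/(500(d+1))$ and
\[
\G=\{E\in\R:\ L(E)\ge(1-\sigma)\log(1/\eps)\}.
\]
This set is closed by (F1). If $E\notin\G$, then $\int\log|E-E'|\,d\N<\sigma\log\eps$. So $E$ lies within distance $1$ of the spectrum, and Jensen's inequality gives $\int|E-E'|^{-1/2}\,d\N>\eps^{-\sigma/2}$. By Chebyshev's inequality,
\begin{equation}\label{e:G}
|\{L=0\}|\le|\R\setminus\G|\le C\eps^{\sigma/2}.
\end{equation}

For $0<\nu\le\eps^{1/2}$, put $M=\lceil\nu^{-1/2}\rceil$ and
\[
\G_\nu=\{x:\ |x|\le\|v\|_\infty+3,\ \dist(x,\G)\le2\nu\}.
\]
Write $z=x+i\nu$ and $R=(H(\theta)-z)^{-1}$. The next lemma follows the transfer matrix method of \cite{DT07,JM17}.

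\begin{lem}\label{l:conf}
For $x\in\G_\nu$ and every $\theta$, we have $\|\mathbf 1_{\{|n|>M\}}R\delta_0\|\le\nu^{20}$.
\end{lem}

\begin{proof}
Choose $E\in\G$ with $|E-z|\le3\nu$. Let $k$ be the least integer with $\eps^k\le\nu^{60}$. Then $k\ge30$, and $\eps^k\ge\nu^{62}$ because $\eps\ge\nu^2$. By (F1) there is $\theta_0$ with $\|A_k(\theta_0,E)\|\ge\eps^{-(1-\sigma)k}$. Telescoping gives
\[
\|A_k(\theta',z)-A_k(\theta_0,E)\|\le k(C/\eps)^k\big(|\theta'-\theta_0|+3\nu\big).
\]
For small $\eps$ we have $4kC^k\le\eps^{-\sigma k}$ and $3\nu\le\nu^{125\sigma}\le\eps^{2\sigma k}$. Therefore
\[
\|A_k(\theta',z)\|\ge\tfrac12\eps^{-(1-\sigma)k}\ge\nu^{-50}\qquad\text{whenever }|\theta'-\theta_0|\le\nu^{125\sigma}.
\]
By Lemma \ref{l:equi}, every orbit segment of length $C\nu^{-1/4}$ meets this ball. Since $k\le62\log(1/\nu)$, there is an interval $[a,b]\subset[1,M]$ with $|P_{[a,b]}(\theta,z)|\ge\frac12\nu^{-50}$. By \eqref{e:cramer}, $\eps|R^{[a,b]}(a,b)|\le2\nu^{50}$.

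Let $R_-$ be the resolvent of the restriction to $(-\infty,b]$. The resolvent identity and \eqref{e:poisson} give, for $n>b$,
\[
R(n,0)=-\eps R(n,b+1)R_-(b,0),\qquad R_-(b,0)=-\eps R^{[a,b]}(b,a)R_-(a-1,0).
\]
All these resolvents have norm at most $1/\nu$. Hence $\|\mathbf 1_{\{n>b\}}R\delta_0\|\le2\nu^{48}$. The left half-line is handled in the same way.
\end{proof}

\subsection{The off-diagonal mass}

\begin{lem}\label{l:mott}
For $0<\nu\le\eps^{1/2}$,
\[
\m\big(\{\nu/2<|E-E'|\le\nu,\ \dist(E,\G)\le\nu\}\big)\le C\nu^{1/2}.
\]
\end{lem}

\begin{proof}
Put $T=RWR^2-R^2WR$. Then
\[
\Tr(T^*T)=\int\Phi_x(E,E')\,d\m,\qquad\Phi_x(E,E')=\frac{(E-E')^2}{|E-z|^4|E'-z|^4}.
\]
Let $(E,E')\in\operatorname{supp}\m$ be a pair as in the statement. Every $x\in[E-\nu,E+\nu]$ belongs to $\G_\nu$ and satisfies $\Phi_x(E,E')\ge c\nu^{-6}$. So the mass to be estimated is at most
\begin{equation}\label{e:T}
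C\nu^5\int_{\G_\nu}\Tr(T^*T)\,dx.
\end{equation}

Let $\Lambda=[-5M,5M]$, and define $T^\Lambda$ like $T$, with $R^\Lambda$ in place of $R$. We compare the two operators for $x\in\G_\nu$. Let $\phi$ be supported in $[-jM,jM]$ with $j\le3$, and let $\phi'$ be the restriction of $R\phi$ to $[-(j+1)M,(j+1)M]$. Lemma \ref{l:conf}, applied about each site, gives $\|R\phi-\phi'\|\le C\nu^{19}\|\phi\|$. Since $(H^\Lambda-z)\phi'=(H-z)\phi'$, it follows that $\|R^\Lambda\phi-\phi'\|\le C\nu^{18}\|\phi\|$.

Using this three times, we get $\|(T-T^\Lambda)\delta_n\|\le C\nu^{16}$ for $|n|\le M$. By covariance, $\Tr(T^*T)=\int\|T\delta_n\|^2\,d\theta$ for every $n$. Averaging over $|n|\le M$ gives
\[
\Tr(T^*T)\le\frac1M\int\|T^\Lambda\|_{\mathrm{HS}}^2\,d\theta+C\nu^{32}.
\]

In the eigenbasis of $H^\Lambda$ we have $\|T^\Lambda\|^2_{\mathrm{HS}}=\sum_{i\ne k}|\langle\psi_i,W\psi_k\rangle|^2\,\Phi_x(\E_i,\E_k)$. Also
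\[
\nu^5\int_\R\Phi_x(E,E')\,dx\le\frac{C\nu^2(E-E')^2}{((E-E')^2+\nu^2)^2}\le\frac{C\nu}{|E-E'|}.
\]
Apply the second inequality of \eqref{e:curv} in the variable $\theta_m$. It bounds \eqref{e:T} by $CM^{-1}\nu M^2+C\nu^{37}\le C\nu^{1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:ac}]
The second claim is \eqref{e:G}. For the first, cover the pairs with $E\ne E'$ by three classes.

\emph{Pairs with $|E-E'|>\eps^{1/2}$.} We have $\int(E-E')^2\,d\m\le\sup_\theta\|[H,W]\|^2\le C\eps^2$. So these pairs have mass at most $C\eps$.

\emph{Pairs with $0<|E-E'|\le\dist(E,\G)$.} Take a Whitney decomposition of the bounded open set $\R\setminus\G$ into intervals $J$ with $\dist(J,\G)\le4|J|$. If $E\in J$, then $E$ and $E'$ both lie in the concentric interval of length $11|J|$. By Lemma \ref{l:sum} and \eqref{e:G}, these pairs have mass at most $C\sum|J|\le C\eps^{\sigma/2}$.

\emph{Pairs with $\dist(E,\G)<|E-E'|\le\eps^{1/2}$.} Sum Lemma \ref{l:mott} over $\nu=2^{-j}\eps^{1/2}$, $j\ge0$. The total is at most $C\eps^{1/4}$.

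Together with Lemma \ref{l:sum}, this gives $\m(X\times\R)\le C|X|+C\eps^{\sigma/2}$. Now use \eqref{e:marg} and sum over $m$.
\end{proof}

\section{Failure of a frequency-independent threshold}\label{s:neg}

We prove Theorem \ref{t:neg}. At frequency $1/q$, the top band of the cosine potential moves by an exponentially small amount as the phase varies. We cancel this motion by an exponentially small change of $v$. Other constructions of large potentials with zero or anomalously small exponent appear in \cite{Bje06,WY13}.

Fix $\eps>0$, and put $\omega=e^{i\pi/2q}$. On $\ell^2(\Z/q\Z)$ define
\[
(G(\theta)\psi)(n)=\eps\big(\omega\psi(n+1)+\bar\omega\psi(n-1)\big)+\cos\big(2\pi(\theta+n/q)\big)\psi(n).
\]
Since $\omega^q=i$, Floquet theory shows that the eigenvalues of $G(\theta)$ are simple. They are the energies at which the $q$-step transfer matrix of the cosine potential, at frequency $1/q$, has trace zero. The largest one, $\lambda(\theta)$, is real-analytic and $1/q$-periodic. Testing with a vector that is constant on about $\sqrt q$ sites shows that $\lambda\to1+2\eps$ uniformly as $q\to\infty$.

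\begin{lem}\label{l:flat}
For every finite $K$, $\|\lambda-\lambda(0)\|_{C^K}\to0$ as $q\to\infty$.
\end{lem}

\begin{proof}
We use the following observation twice. Suppose that on an arc of about $q/2$ sites, an eigenvalue exceeds the diagonal entries by twice the modulus of the hopping plus a fixed margin. Then its unit eigenvector satisfies $|\psi(n)|\le e^{-c}\max_\pm|\psi(n\pm1)|$ on the arc. It is therefore $O(e^{-cq})$ near the middle of the arc. Here $c>0$ may change from line to line.

\emph{Step 1: $|\lambda'|\le e^{-cq}$.} In the Fourier basis, $G(\theta)$ has hopping $\frac12e^{\pm2\pi i\theta}$ and diagonal entries $2\eps\cos(2\pi k/q+\pi/2q)$. The observation applies on the arc where these entries are negative. A diagonal unitary conjugation moves all dependence on $\theta$ to a single bond in the middle of that arc, where the hopping becomes $\frac12e^{\pm2\pi iq\theta}$. The Feynman--Hellmann formula now gives the claim.

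\emph{Step 2: the gap below $\lambda(\theta)$ is at least $e^{-o(q)}$, uniformly in $\theta$.} Suppose instead that for some $\gamma>0$ and infinitely many $q$, the gap is less than $e^{-\gamma q}$ at some $\theta$. Both top eigenvalues then tend to $1+2\eps$. Their unit eigenvectors $\psi_1,\psi_2$ satisfy
\[
\sum_n\big(1-\cos2\pi(\theta+n/q)\big)|\psi_i(n)|^2\to0.
\]
So they have mass $1-o(1)$ on an arc $I$ of $o(q)$ sites.

By the observation, both are exponentially small in the middle of the arc where the cosine is negative. Cut the circle there and multiply by $\omega^n$. We obtain two finitely supported orthonormal sequences on $\Z$ that solve the Schr\"odinger recurrence at energy $\lambda(\theta)$ up to errors $O(e^{-cq})$. Their Wronskian is therefore $O(e^{-cq})$ at every site.

Hence some unit linear combination is $O(e^{-cq})$ at the first two sites of $I$. Along $I$ the recurrence amplifies this by at most $C^{|I|}=e^{o(q)}$. The combination thus has mass $o(1)$ on $I$, which is a contradiction.

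\emph{Step 3.} By Step 2, $\lambda$ has a bounded holomorphic extension to a strip of width $e^{-o(q)}$. Cauchy's estimates give $\|\lambda\|_{C^{2K}}\le e^{o(q)}$. Interpolating with the bound $\|\lambda-\lambda(0)\|_\infty\le e^{-cq}$ from Step 1 proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:neg}]
Fix a large $q$, and put $E_0=\lambda(0)$ and $v(\theta)=\cos2\pi\theta+E_0-\lambda(\theta)$. By Lemma \ref{l:flat}, $v$ is $\eta$-close to the cosine in $C^K$. For $\alpha=1/q$,
\[
E_0-v(\theta+n\alpha)=\lambda(\theta)-\cos2\pi(\theta+n\alpha).
\]
So $A_q(\theta,E_0)$ has trace zero and $A_{2q}(\theta,E_0)=-I$ for all real $\theta$. By analyticity the same holds on a strip $|\operatorname{Im}\theta|\le y_0$.

Let $L(E,y)$ be the exponent of the cocycle at phases $\theta+iy$. By continuity of $A_{2q}$ and subadditivity, $L(E,y_0)\le\pi y_0$ for all $\alpha$ near $1/q$ and all $E$ in an open interval $J\ni E_0$.

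For irrational $\alpha$, Avila's global theory \cite{Avi15} provides two facts. The function $y\mapsto L(E,y)$ is even, convex and nonnegative, with one-sided slopes in $2\pi\Z$. If its right slope at $0$ vanishes and $L(E)>0$, then $E$ is not in the spectrum. In our situation the right slope at $0$ is at most $\pi$, so it vanishes. Hence $L=0$ on the spectrum in $J$.

At frequency $1/q$, $E_0$ lies in the spectrum of $H(0)$. By strong continuity in $\alpha$, the interval $J$ meets the spectrum for all nearby $\alpha$. For irrational $\alpha$ the spectrum does not depend on $\theta$, so $\mathbf 1_J(H(\theta))\ne0$ for every $\theta$. An exponentially decaying eigenvector would make $\|A_n\|=\|A_n^{-1}\|$ grow exponentially. By (F2), this is impossible when $L(E)=0$.
\end{proof}

\appendix
\section{Proofs of preliminaries}

\begin{proof}[Proof of Lemma \ref{l:equi}]
Convolve $f$ with the product Fej\'er kernel of order $D$. This changes $f$ by at most $CD^{-1/2}\operatorname{Lip}f$. The result has $O(D^d)$ nonconstant Fourier modes, and each has orbit average at most $C\|f\|_\infty D^\tau/\ell$. Take $D=\lceil\ell^{2c_0}\rceil$. For the second claim, apply the first to $f(\theta)=\max\{r-|\theta-\theta_0|,0\}$, whose integral is comparable to $r^{d+1}$.
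\end{proof}

\begin{proof}[Proof of Lemma \ref{l:curv}]
Put $F_j=E_1+\dots+E_j$. In the second-order perturbation formula for $F_j$, the terms with both indices at most $j$ cancel. This leaves
\[
F_j''=\sum_{i\le j}\langle\psi_i,G''\psi_i\rangle-2\sum_{i\le j<k}\frac{|\langle\psi_i,G'\psi_k\rangle|^2}{E_k-E_i}\le\ell D.
\]
If $G$ is periodic, then $\int_0^1F_j''=0$, so $\int_0^1|F_j''|\le2\ell D$. Since $E_j=F_j-F_{j-1}$, this gives the first bound in \eqref{e:curv}. It also shows that twice the double sum has integral at most $\ell D$. Summing over $j$ gives the second bound, because each pair $i<k$ occurs at least once.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:sard}]
Let $P(\theta,E)=\det(E-G(\theta))$, a polynomial of degree at most $(K+1)\ell$. The eigenvalues are simple, so the set in question is the projection to the $E$-axis of the compact set
\[
S=\{(\theta,E)\in Q\times\R:\ P=0,\ |\nabla_\theta P|^2\le\rho^2(\partial_EP)^2\}.
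\]
For $E$ in the projection, let $\theta(E)$ be the lexicographically smallest point of the fiber. This function is semialgebraic, hence piecewise $C^1$.

Call a point of the projection \emph{ordinary} if, on some neighborhood of it, $\theta(\cdot)$ is defined and continuous and each of its coordinates is constant or strictly monotone. All but finitely many points are ordinary. The remaining points are described by a first-order formula whose length and number of variables depend only on $d$, in polynomials of degree $O(\ell)$. Effective quantifier elimination \cite[Chapter 14]{BPR06} describes them by $\ell^C$ polynomials in $E$ of degree at most $\ell^C$. After enlarging $C$, there are therefore at most $\ell^C$ such points.

These points cut the projection into at most $\ell^C$ intervals. On each one, every coordinate of $\theta(E)$ is monotone, so the curve $\theta(E)$ has length at most $dr$. By continuity and simplicity of the eigenvalues, $E=E_j(\theta(E))$ for a single $j$ along the curve. Since $|\nabla E_j|\le\rho$ there, the interval has length at most $d\rho r$.
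\end{proof}

\end{document}
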